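# Global weak solutions of compressible MHD in bounded three-dimensional domains for γ > 9/8 and at the logarithmic endpoint

Claude

*Autonomous unpublished manuscript*

**Abstract.** Hu and Wang constructed global finite-energy weak solutions of the compressible magnetohydrodynamic (MHD) equations in a bounded three-dimensional domain for the pressure $a\rho^\gamma$ with $\gamma>3/2$. We extend this to every $\gamma>9/8$, and to the pressure $a\rho^{9/8}\log^\kappa(e+\rho)$ with $\kappa>39/8$. Both results are new for the no-slip Navier–Stokes problem as well. We also prove that the density of every bounded-energy weak solution lies in $L^q_{\rm loc}$ for all $q<\gamma/2+\sqrt{\gamma^2/4+\gamma/3}$. This exponent exceeds $\gamma+1/4$.

## 1. Introduction

### 1.1. The problem

Let $\Omega\subset\mathbb R^3$ be a bounded domain of class $C^{2,\alpha_0}$, $\alpha_0>0$. We consider

$$
\begin{aligned}
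&\rho_t+\operatorname{div}(\rho u)=0,\\
&(\rho u)_t+\operatorname{div}(\rho u\otimes u)+\nabla p(\rho)=\mu\Delta u+(\lambda+\mu)\nabla\operatorname{div}u+\operatorname{curl}H\times H,\\
&H_t-\operatorname{curl}(u\times H)=-\nu\operatorname{curl}\operatorname{curl}H,\qquad \operatorname{div}H=0,
\end{aligned}\tag{1.1}
$$

with $u|_{\partial\Omega}=0$ and constants $\mu,\nu>0$, $2\mu+3\lambda>0$. The pressure is

$$p(s)=as^\gamma\log^\kappa(e+s),\qquad a>0,\quad 1<\gamma\le2,\quad\kappa\ge0.$$

The isentropic case is $\kappa=0$, and larger isentropic exponents are covered by [HW]. The function $p$ is increasing and convex, because $s\log^{\kappa/\gamma}(e+s)$ is. It satisfies $p(2s)\le Cp(s)$. The internal energy $\mathcal P(s)=s\int_0^sp(\sigma)\sigma^{-2}d\sigma$ is convex and comparable to $p$.

The magnetic field takes values in one of the spaces

$$V=\{H\in H_0^1(\Omega):\operatorname{div}H=0\}\quad\text{or}\quad V=\{H\in H^1(\Omega):\operatorname{div}H=0,\ H\cdot n|_{\partial\Omega}=0\}.$$

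On both, $\|H\|_{H^1}\le C(\|H\|_2+\|\operatorname{curl}H\|_2)$. The induction equation is understood as

$$\frac d{dt}\int_\Omega H\cdot\varphi=\int_\Omega(u\times H-\nu\operatorname{curl}H)\cdot\operatorname{curl}\varphi\qquad(\varphi\in V).\tag{1.2}$$

The first space encodes the Dirichlet condition of [HW]. Together with $\operatorname{div}H=0$, that condition overdetermines the induction equation, so we use solenoidal test fields. The second space describes a perfectly conducting wall. For it, the Helmholtz decomposition shows that (1.2) implies the induction equation in distributions.

*Finite-energy data* are $\rho_0\ge0$, $m_0$ with $m_0=0$ on $\{\rho_0=0\}$, and $H_0$ in the $L^2$-closure of $V$, such that

$$E_0=\int_\Omega\Big(\frac{|m_0|^2}{2\rho_0}+\mathcal P(\rho_0)+\frac{|H_0|^2}2\Big)<\infty.$$

Call $b\in C^1[0,\infty)$ *admissible* if it is constant for large arguments. Following [HW], a *finite-energy weak solution* has the following properties on each finite interval $(0,T)$.

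1. We have $0\le\rho\in C([0,T];L^1)$, $u\in L^2(0,T;H^1_0)$, $\rho u\in C_w([0,T];L^{2\gamma/(\gamma+1)})$ and $H\in L^2(0,T;V)\cap C_w([0,T];L^2)$. The initial values are $\rho_0,m_0,H_0$.
2. The momentum equation holds in $\mathcal D'((0,T)\times\Omega)$, and (1.2) holds in $\mathcal D'(0,T)$.
3. With $\rho,u$ extended by zero, the continuity equation holds in $\mathcal D'((0,T)\times\mathbb R^3)$. So does, for every admissible $b$,
$$b(\rho)_t+\operatorname{div}(b(\rho)u)=(b(\rho)-\rho b'(\rho))\operatorname{div}u.\tag{1.3}$$
4. For a.e. $t$,
$$\int_\Omega\Big(\frac{\rho|u|^2}2+\mathcal P(\rho)+\frac{|H|^2}2\Big)(t)+\int_0^t\!\!\int_\Omega\big(\mu|\nabla u|^2+(\lambda+\mu)|\operatorname{div}u|^2+\nu|\operatorname{curl}H|^2\big)\le E_0.$$

### 1.2. Best previous results

For (1.1), the best range I know is $\gamma>3/2$, due to Hu and Wang [HW]. They also study convergence to equilibrium. An exponential rate in the same range is given in [PS].

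For the Navier–Stokes system ($H=0$), Lions [L] treated $\gamma\ge9/5$, and Feireisl, Novotný and Petzeltová [FNP] treated $\gamma>3/2$. That theory gives $\rho\in L^{5\gamma/3-1}_{\rm loc}$. Two preprints of November 2026 go below $3/2$.

- Hong, Peng and Zhu [HPZ] prove existence on the torus for $\gamma>4/3$, with $\rho\in L^q$ for $q<\gamma+1/6$. They state in a remark that their result extends to $\mathbb R^3$ and to smooth bounded domains.
- Liu and Zhang [LZ] prove existence on $\mathbb R^3$ for $\gamma>9/8$. They bound $\rho u$ in $L^2_t\dot H^{-1+\alpha}_x$ for $0<2\alpha<\min\{\frac16,\frac{8\gamma-9}{4\gamma+1}\}$.

### 1.3. New results

Let

$$q_*=\frac\gamma2+\sqrt{\frac{\gamma^2}4+\frac\gamma3}.$$

This is the positive solution of $q=\gamma+q/(3q+1)$. In particular, $q_*>\gamma+1/4$.

**Theorem 1.** *Assume*

$$\gamma>9/8,\qquad\text{or}\qquad\gamma=9/8\ \text{ and }\ \kappa>39/8.\tag{1.4}$$

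*For either choice of $V$ and all finite-energy data, (1.1) has a finite-energy weak solution on $(0,\infty)\times\Omega$. Its density belongs to $L^q_{\rm loc}((0,\infty)\times\Omega)$ for all $q<q_*$. As $t\to\infty$,*

$$\rho(t)\to\frac1{|\Omega|}\int_\Omega\rho_0\ \text{ in }L^s(\Omega)\quad(1\le s<\gamma),\qquad\int_t^{t+1}\big(\|u\|_{H^1}^2+\|\operatorname{curl}H\|_2^2\big)\to0.$$

The proof rests on two interior estimates. They require no boundary condition, and they allow any $L^2$ stress and any $L^1$ force.

Let $\eta(x)=c\exp(-\sqrt{1+|x|^2})$ with $\int\eta=1$, and let $\eta_r=r^{-3}\eta(\cdot/r)$. Convolution with $\eta_r$ acts in $x$.

**Theorem 2.** *Let $1<\gamma\le2$ and $\kappa\ge0$. Let $O\subset\mathbb R\times\mathbb R^3$ be a bounded open cylinder. Suppose that $\rho\ge0$, $P\ge p(\rho)$ and, in $\mathcal D'(O)$,*

$$\rho_t+\operatorname{div}(\rho u)=0,\qquad(\rho u)_t+\operatorname{div}(\rho u\otimes u)+\nabla P=\operatorname{div}\mathbb S+F.$$

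*Suppose also that*

$$\|\rho+\rho|u|^2+P\|_{L^\infty_tL^1_x}+\|\mathbb S\|_{L^2(O)}+\|F\|_{L^1(O)}\le M.$$

*Then the following hold for every compact $K\subset O$.*

*(a) For $1\le q<q_*$ and $\Lambda\ge1$,*

$$\|\rho\|_{L^q(K)}\le C,\qquad\iint_{K\cap\{\rho>\Lambda\}}P\le C\Lambda^{-q/(3q+1)}.$$

*(b) For $0<r\le1/2$,*

$$r^2\big\|\eta_r*\big(\mathbf 1_K\,\rho(1+|u|)\big)\big\|_{L^2(\mathbb R^4)}^2\le C\,r^{\frac{8\gamma-9}{4\gamma+1}}\Big(\log\frac1r\Big)^{\frac{3-4\kappa}{4\gamma+1}}.$$

*The constants depend only on $M,K,O,a,\gamma,\kappa,q$, and are unchanged by translations.*

These theorems improve the earlier results in four ways.

- In bounded domains, the threshold drops from $3/2$ to $9/8$ for MHD, and from the announced $4/3$ to $9/8$ for Navier–Stokes. (If $H_0=0$, the construction gives $H=0$.)
- The second case of (1.4) allows pressures that grow more slowly than every pressure covered by the existence theorem of [LZ].
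- The interior integrability exponent $q_*$ exceeds $\gamma+1/6$. It also exceeds $5\gamma/3-1$ for $\gamma\le1.93$. For example, $\rho\in L^2_{\rm loc}$ for $\gamma>12/7$, where the earlier bounds require $\gamma\ge9/5$.
- Part (b) is a local form of the Liu–Zhang estimate. It controls $\rho|u|$ rather than $\rho u$, and it has no cap at $1/6$.

I do not settle the pure power laws with $1<\gamma\le9/8$. The large-time statement is weaker than those available for $\gamma>3/2$.

**Origin of the ideas.** Testing a positive space-time tensor with convex functions is Serre's compensated integrability [S]. Capping the Hessian of the test function to pay for an $L^2$ stress appears in [HPZ]. The new ingredient in (a) is a space-time obstacle problem, which also confines the test function to a set of small measure. Its analysis uses the Alexandrov–Bakelman–Pucci contact-set argument and a convex-envelope argument as in [ALL].

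The power of $r$ in (b) is due to [LZ]. So is the strategy of combining a projected determinant inequality with a covering argument, and then using the momentum bound in the effective-flux commutator. The gain of half a derivative in Section 4 is the velocity-averaging computation of [GLPS]. The final density argument is that of [L, FNP]. No theorem of [HPZ] or [LZ] is assumed.

## 2. Localization

We use three facts about positive semidefinite symmetric matrices $X,Y$ and numbers $c\ge0$. Put $J=\operatorname{diag}(0,1,1,1)$, with index $0$ denoting time. Then

$$X:Y\ge d(\det X\det Y)^{1/d}\quad\text{in dimension }d,\tag{2.1}$$

$$\det(X+cJ)\ge X_{00}c^3\quad(d=4),\qquad\det(X+cI)\ge c^2\operatorname{tr}X\quad(d=3).\tag{2.2}$$

The first is the arithmetic–geometric mean inequality. The other two follow by expanding in principal minors.

In the setting of Theorem 2, take $\xi\in C_c^\infty(O)$ with $0\le\xi\le1$, supported in an open unit cube. We translate that cube to $(0,1)^4$. Finitely many sets $\{\xi=1\}$ of this kind cover $K$. Put

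$$\varrho=\xi^2\rho,\qquad\Pi=\xi^2P,\qquad\Sigma=\xi^2\mathbb S.$$

Convexity and $p(0)=0$ give $\Pi\ge p(\varrho)$. On $\mathbb R^4$,

$$\varrho_t+\operatorname{div}(\varrho u)=\sigma,\qquad(\varrho u)_t+\operatorname{div}(\varrho u\otimes u)+\nabla\Pi=\operatorname{div}\Sigma+f,\tag{2.3}$$

where

$$\sigma=\sqrt\varrho\,\sigma_0,\qquad\sigma_0=2\sqrt\rho\,(\xi_t+u\cdot\nabla\xi),\qquad f=\sigma u+(PI-\mathbb S)\nabla\xi^2+\xi^2F.$$

These fields satisfy

$$\|\varrho+\varrho|u|^2+\Pi\|_{L^\infty_tL^1_x}+\|\Sigma\|_2+\|\sigma_0\|_2+\|\sigma\|_1+\|f\|_1\le C.\tag{2.4}$$

## 3. The pressure estimate

In this section $z=(t,x)\in\mathbb T^4=\mathbb R^4/\mathbb Z^4$, and $D^2$ is the space-time Hessian.

### 3.1. An obstacle problem

**Lemma 3.1.** *Let $A$ be a smooth positive definite symmetric matrix field on $\mathbb T^4$, and let $g\ge0$ be smooth. Let $h>0$, $L\ge3$, $0<\omega<1$ and $Q=\operatorname{diag}(h,1,1,1)$. Assume*

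$$gJ\le LA,\qquad\int_{\mathbb T^4}\frac{g^4}{\det A}\le h\omega.$$

*Then there is $\psi\in C^{1,1}(\mathbb T^4)$ with $\psi\le0$ and $|\{\psi<0\}|\le\omega$ such that, almost everywhere,*

$$Q+D^2\psi\ge0,\qquad J:(Q+D^2\psi)\le L,\qquad A:(Q+D^2\psi)\ge g.\tag{3.1}$$

**Proof.** *Step 1: a penalized problem.* Let $\pi(z)=\frac12z\cdot Qz$ on $\mathbb R^4$. Let $\mathcal K$ be the set of periodic $\psi\le0$ for which $\pi+\psi$ is convex. It is closed in $C(\mathbb T^4)$, and its elements satisfy $|\partial_i\psi|\le Q_{ii}$.

For continuous periodic $\phi$, let $\pi+\Gamma\phi$ be the convex envelope of $\pi+\min(\phi,0)$. Translations change $\pi$ by affine functions, so $\Gamma\phi$ is periodic. Thus $\Gamma$ maps into $\mathcal K$. It is nonexpansive in the supremum norm.

Fix $0<\tau<1$. For $\psi\in\mathcal K$, Schauder theory gives a unique $\phi\in C^2(\mathbb T^4)$ solving

$$\tau\big(A:(Q+D^2\phi)-g\big)=\phi-\psi+\tau^2\phi.\tag{3.2}$$

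By the maximum principle, $\psi\mapsto\phi$ has Lipschitz constant at most $(1+\tau^2)^{-1}$. Hence $\psi\mapsto\Gamma\phi$ has a fixed point. From now on $\psi$ is this fixed point, and $w=\pi+\psi$. In particular $\psi\le\min(\phi,0)$.

*Step 2: contact points.* Call $z$ a contact point if $\psi(z)=\min(\phi(z),0)$. At such a point, put $X(z)=Q$ if $\psi(z)=0$, and $X(z)=Q+D^2\phi(z)$ otherwise.

In the second case, $\pi+\phi$ touches the convex function $w$ from above, so $X(z)\ge0$. Also $\phi(z)=\psi(z)<0$, so (3.2) gives

$$A(z):X(z)\le g(z).\tag{3.3}$$

If $g(z)>0$, then $gJ\le LA$ yields $J:X(z)\le L$. If $g(z)=0$, then $X(z)=0$.

Thus at every contact point, $0\le X(z)\le C_1I$ and $J:X(z)\le L$, with $C_1$ independent of $\tau$. Since $w$ is touched from above at $z$,

$$w(z+y)+w(z-y)-2w(z)\le y\cdot X(z)y+o(|y|^2).\tag{3.4}$$

*Step 3: arbitrary points.* The function $\pi+\min(\phi,0)$ is continuous and superlinear. By Carathéodory's theorem, every $z$ is therefore a finite convex combination $\sum\theta_iz_i$ of contact points, with $\theta_i>0$ and $w(z)=\sum\theta_iw(z_i)$.

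Since $w(z\pm y)\le\sum\theta_iw(z_i\pm y)$, inequality (3.4) holds at $z$ with the matrix $\sum\theta_iX(z_i)$. A continuous function on a line whose upper symmetric second derivative is everywhere nonpositive is concave. Hence $w-C_1|z|^2/2$ is concave. It follows that $w\in C^{1,1}$ and

$$0\le D^2w\le C_1I,\qquad J:D^2w\le L\quad\text{a.e.}$$

*Step 4: the measure of $N=\{\psi<0\}$.* We bound $\det D^2w$ almost everywhere.

- At a noncontact point, $w$ is affine on an open segment through the point. So $\det D^2w=0$.
- At a contact point in $N$, we have $0\le D^2w\le X$. So $\det D^2w\le g^4/\det A$, by (2.1) and (3.3).
- Outside $N$, we have $D^2\psi=0$. So $\det D^2w=h$.

The determinant is a null Lagrangian, so $\int_{\mathbb T^4}\det(Q+D^2\psi)=h$. Consequently

$$h|N|=\int_N\det D^2w\le h\omega.$$

*Step 5: the limit $\tau\to0$.* Since $|N|<1$, the function $\psi$ vanishes somewhere. It is therefore bounded uniformly in $\tau$. By the maximum principle, so is $\phi$. Integrating (3.2) and moving the derivatives onto $A$ gives

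$$\|\phi-\psi\|_1=\int(\phi-\psi)=O(\tau).$$

Equation (3.2) also gives $A:(Q+D^2\phi)\ge g-O(\tau)$.

Along a subsequence, $\psi$ converges uniformly and weakly-* in $W^{2,\infty}$, and $\phi$ converges in $L^1$ to the same limit. The three inequalities (3.1) follow in distributions, hence almost everywhere. The bound on $|\{\psi<0\}|$ follows from Fatou's lemma. ∎

### 3.2. Proof of Theorem 2(a)

**Proposition 3.2.** *Assume (2.3), (2.4) and $\|\varrho\|_{L^q}\le C$ for some $q\ge1$. Then*

$$Y:=\iint_{\{\varrho>\Lambda\}}\Pi\le C\Lambda^{-q/(3q+1)}\qquad(\Lambda\ge1).$$

**Proof.** Since $Y\le C$, it suffices to show $\omega\le C\Lambda^{-q/(3q+1)}$ whenever $\Lambda^{-q}<\omega<\min(Y,1)$. Fix such an $\omega$.

Regard the localized fields as periodic. A superscript $\epsilon$ denotes space-time mollification. With $U=(1,u)$, put

$$A=(\varrho U\otimes U+\Pi J)^\epsilon+\epsilon I,\qquad\tilde\varrho=\varrho^\epsilon+\epsilon,\qquad\tilde\Pi=\Pi^\epsilon+\epsilon.$$

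Then $A\ge\tilde\Pi J$ and $A_{00}=\tilde\varrho$. By (2.2), $\det A\ge\tilde\varrho\tilde\Pi^3$.

Let $E=\{\tilde\varrho>\Lambda\}$. By Fatou's lemma, we can choose $\epsilon\le1$ with $\int_E\tilde\Pi>\omega$. Choose a smooth $\zeta$ supported in $E$, with $0\le\zeta\le1$ and $\int\zeta\tilde\Pi=\omega$.

Let $\Theta\ge3$ be a constant to be fixed. Constants $C$ below do not depend on it. Set

$$L=\Theta/\omega,\qquad h=L^4/\Lambda,\qquad g=L\zeta\tilde\Pi,\qquad\Xi=h\omega^{1-1/q}.$$

Then $gJ\le LA$ and $g^4/\det A\le h\zeta\tilde\Pi$, so Lemma 3.1 applies. Let $\psi$ be the resulting function and $N=\{\psi<0\}$. The $L^q$ bound and $\Lambda^{-q}<\omega$ give

$$h\int_{N\cup E}\tilde\varrho\le Ch\big(\omega^{1-1/q}+\Lambda^{1-q}\big)\le C\Xi.\tag{3.5}$$

Since $D^2\psi=0$ a.e. outside $N$, and $\int A:J\le C$,

$$\Theta=\int g\le\int_{N\cup E}A:(Q+D^2\psi)\le C+C\Xi+\int A:D^2\psi.\tag{3.6}$$

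By (2.3),

$$\int A:D^2\psi=\int\Sigma^\epsilon:D_x^2\psi-\int f^\epsilon\cdot\nabla_x\psi-\int\sigma^\epsilon\psi_t.$$

We bound these three terms.

*The stress.* The function $\Delta_x\psi$ has mean zero, vanishes a.e. outside $N$, and takes values in $[-3,L]$. Thus $\|\Delta_x\psi\|_1\le6\omega$, and

$$\|D_x^2\psi\|_2^2=\|\Delta_x\psi\|_2^2\le6L\omega=6\Theta.$$

The stress term is at most $C\sqrt\Theta$.

*The force.* Since $|\nabla_x\psi|\le\sqrt3$, this term is at most $C$.

*The mass source.* Since $|N|\le\omega<1$, every $(t,x)$ has a zero $(t',x')$ of $\psi$ with $|t-t'|\le\omega$ and $|x-x'|\le1$. The gradient of $\psi$ vanishes at that zero. Hence $D^2\psi\ge-Q$ gives

$$|\psi|\le1+h\omega^2\le1+\Xi.$$

Taking $s=\psi_t/h$ in $0\ge\psi(t+s,x)\ge\psi+s\psi_t-hs^2/2$ gives $\psi_t^2\le2h|\psi|$. Moreover, $|\sigma^\epsilon|^2\le\tilde\varrho\,(\sigma_0^2)^\epsilon$ by Cauchy–Schwarz. Using (3.5),

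$$\Big|\int\sigma^\epsilon\psi_t\Big|\le C\Big((1+\Xi)\,h\int_N\tilde\varrho\Big)^{1/2}\le C(1+\Xi).$$

Now (3.6) reads $\Theta\le C(1+\sqrt\Theta+\Xi)$. Fix $\Theta$ so large that this forces $\Xi\ge1$. Since $\Xi=\Theta^4\Lambda^{-1}\omega^{-3-1/q}$, we conclude that $\omega\le C\Lambda^{-q/(3q+1)}$. ∎

To prove Theorem 2(a), suppose that $\rho$ is bounded in $L^q$ on every compact subset of $O$. This holds for $q=1$. Proposition 3.2 gives the stated pressure tail on every compact $K$. Since $P\ge a\rho^\gamma$,

$$|K\cap\{\rho>\Lambda\}|\le C\Lambda^{-\gamma-q/(3q+1)}.$$

Thus $\rho$ is locally bounded in $L^{\tilde q}$ for every $\tilde q<\gamma+q/(3q+1)$. The map $q\mapsto\gamma+q/(3q+1)$ is continuous and increasing, and it exceeds $q$ on $[1,q_*)$. Finitely many steps therefore reach any $q<q_*$. ∎

## 4. The momentum estimate

We now regard the localized fields as compactly supported on $\mathbb R^4$. Write $g_r=\eta_r*g$ and $\ell=\log(1/r)$, for $0<r\le1/2$. Note that $|\nabla\eta_r|\le\eta_r/r$.

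**Lemma 4.1.** *There are $v_+\in B_1(2e_1)$ and $v_-\in B_1(-2e_1)$ with the following property. For $v=v_\pm$, $k=\varrho|u-v|^2$, every $0<r\le1/2$ and every bounded open $G\subset\mathbb R^3$,*

$$\int_{\mathbb R}\int_G(k_r\Pi_r^2)^{1/3}(t,y+tv)\,dy\,dt\le C\ell^{1/2}|G|^{1/3}.$$

**Proof.** *Choice of $v$.* Write $g^v(y)=\int g(t,y+tv)\,dt$. In terms of the space-time Fourier transform, $\widehat{\Sigma^v}(\xi)=\widehat\Sigma(-v\cdot\xi,\xi)$. Slicing a unit ball $B$ perpendicularly to $\xi$ gives

$$|\xi|\int_B|\widehat\Sigma(-v\cdot\xi,\xi)|^2dv\le C\int_{\mathbb R}|\widehat\Sigma(\tau,\xi)|^2d\tau.$$

Integrating in $\xi$, we find $\int_B\|\Sigma^v\|_{\dot H^{1/2}}^2dv\le C$. So each of the two balls contains a $v$ with $\|\Sigma^v\|_{\dot H^{1/2}}\le C$.

Fix such a $v$, and let $\mathbb B=\varrho(u-v)\otimes(u-v)+\Pi I$. By (2.3),

$$(\partial_t+v\cdot\nabla)\big(\varrho(u-v)\big)+\operatorname{div}\mathbb B=\operatorname{div}\Sigma+f-\sigma v.$$

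Integrating along the lines $x=y+tv$ gives

$$\operatorname{div}\mathbb B^v=\operatorname{div}\Sigma^v+(f-\sigma v)^v.\tag{4.1}$$

All these fields are supported in a fixed ball. Let $0\le\zeta\le1$ be a fixed smooth cutoff equal to $1$ near that ball.

*The test field.* We may assume $G\ne\emptyset$. We use the Brenier–McCann theorem [V, Theorems 2.12 and 4.8] to transport normalized Lebesgue measure from $G$ to $B_1$. It gives a convex $1$-Lipschitz function $w$ on $\mathbb R^3$ such that the absolutely continuous part of the nonnegative measure $D^2w$ satisfies

$$\det D^2_{\rm ac}w=|B_1|/|G|\quad\text{a.e. in }G.$$

Put $\Phi=\zeta\nabla w_r$. Then $|\Phi|\le1$ and $|\nabla\Phi|\le C/r$. Convexity gives $|D^2w_r|\le\Delta w_r$, and $\int\zeta\Delta w_r\le\|\nabla\zeta\|_1$. Hence $\|\nabla\Phi\|_1\le C$. Bounding the squared $L^2$ norm by the product of the $L^1$ and $L^\infty$ norms,

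$$\|\Phi(\cdot+y)-\Phi\|_2^2\le C\min\{|y|^2/r,\ |y|,\ 1\}.$$

Therefore

$$\|\Phi\|_{\dot H^{1/2}}^2=c\int_{\mathbb R^3}\frac{\|\Phi(\cdot+y)-\Phi\|_2^2}{|y|^4}\,dy\le C\ell.$$

Testing (4.1) with $\Phi$ gives

$$\int\mathbb B^v:D^2w_r\le C\|\Sigma^v\|_{\dot H^{1/2}}\|\Phi\|_{\dot H^{1/2}}+C\le C\ell^{1/2}.$$

Move the convolution onto $\mathbb B^v$, and discard the singular part of $D^2w$ and the part outside $G$. The left side is then at least

$$\int_{\mathbb R}\int_G\mathbb B_r(t,y+tv):D^2_{\rm ac}w(y)\,dy\,dt.$$

By (2.2), $\det\mathbb B_r\ge k_r\Pi_r^2$. The lemma now follows from (2.1). ∎

### Proof of Theorem 2(b)

Fix $v=v_\pm$ and $r$. From (2.4), Jensen's inequality and Cauchy–Schwarz,

$$\varrho_r+k_r\le Cr^{-3},\qquad\Pi_r\ge p(\varrho_r),\qquad(\varrho|u-v|)_r\le(\varrho_rk_r)^{1/2}.\tag{4.2}$$

By (2.3), $\varrho_r$ has a continuous representative which is absolutely continuous along each line $x=y+tv$. It vanishes for $t\notin(0,1)$, and

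$$|(\partial_t+v\cdot\nabla)\varrho_r|\le|\sigma|_r+r^{-1}(\varrho_rk_r)^{1/2}.\tag{4.3}$$

For $s>0$, define

$$Z(s)=r^{-2}\iint_{\{\varrho_r>s\}}k_r^{1/3},\qquad G_s=\{y:\varrho_r(t,y+tv)>s\text{ for some }t\}.$$

The set $G_s$ is bounded and open. Lemma 4.1 gives

$$r^6p(s)^2Z(s)^3\le C\ell^{3/2}|G_s|.\tag{4.4}$$

Along every line with $y\in G_s$, the function $\varrho_r$ crosses the interval $(s/2,s)$. Using (4.3) and $k_r^{1/2}\le Cr^{-1/2}k_r^{1/3}$,

$$\frac s2|G_s|\le\iint_{\{s/2<\varrho_r<s\}}|(\partial_t+v\cdot\nabla)\varrho_r|\le C+C(sr)^{1/2}Z(s/2).\tag{4.5}$$

Put

$$\beta_1(s)=\ell^{1/2}r^{-2}s^{-1/3}p(s)^{-2/3},\qquad\beta_2(s)=\ell^{3/4}r^{-11/4}s^{-1/4}p(s)^{-1},$$

so that $\beta_2^2=(sr)^{1/2}\beta_1^3$. Combining (4.4) and (4.5),

$$Z(s)^3\le C\beta_1(s)^3+C\beta_2(s)^2Z(s/2).\tag{4.6}$$

Let $X=\sup_{s>0}Z(s)/(\beta_1(s)+\beta_2(s))$. This is finite: Hölder's inequality gives $Z(s)\le Cr^{-2}p(s)^{-2/3}$, and $Z(s)=0$ for $s\ge Cr^{-3}$. Since $\beta_i(s/2)\le C\beta_i(s)$, inequality (4.6) gives $X^3\le C(1+X)$. Hence $X\le C$, uniformly in $r$.

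By (4.2), $k_r\le Cr^{-2}k_r^{1/3}$. We obtain

$$\iint_{\{\varrho_r>s\}}k_r\le C\min\{1,\ \beta_1(s)+\beta_2(s)\}.$$

The functions $s^{(2\gamma+1)/3}\beta_1(s)$ and $s^{\gamma+1/4}\beta_2(s)$ are nonincreasing, and both exponents exceed $1$. Integrating in $s$ therefore gives, for every $\Lambda>0$,

$$\iint\varrho_rk_r\le C\Lambda\big(1+\beta_1(\Lambda)+\beta_2(\Lambda)\big).$$

Choose $\Lambda=(r^{-11}\ell^{3-4\kappa})^{1/(4\gamma+1)}$. Since $\gamma\le2$, we have $\Lambda\ge1/r$ for all sufficiently small $r$. Then $p(\Lambda)\ge a\Lambda^\gamma\ell^\kappa$, so $\beta_2(\Lambda)\le1/a$. Also $\beta_1(\Lambda)^3\le\beta_2(\Lambda)^2$. By (4.2),

$$r^2\|(\varrho|u-v|)_r\|_2^2\le Cr^2\Lambda=Cr^{\frac{8\gamma-9}{4\gamma+1}}\ell^{\frac{3-4\kappa}{4\gamma+1}}.$$

For $r$ bounded away from zero, this bound follows directly from (2.4). Finally, $1+|u|\le C(|u-v_+|+|u-v_-|)$. Adding the estimates for $v_+$ and $v_-$ proves (b). ∎

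## 5. Proof of Theorem 1

### 5.1. Approximate solutions

We start from the known existence result for rapidly growing pressures. It is [HW, Theorem 2.1 and Remark 2.3], based on [FNP, F].

> Let $\delta,T>0$. Replace $p$ by $p+\delta s^9$ and $\mathcal P$ by $\mathcal P+\delta s^9/8$. For finite-energy data with $\rho_0\in L^9$, there is a finite-energy weak solution on $(0,T)$.

That construction applies to (1.2) with either space $V$, since the magnetic field enters it only in the following ways. For a Galerkin velocity, (1.2) is a uniquely solvable linear parabolic problem. The coupling cancels in the energy identity, because $(\operatorname{curl}H\times H)\cdot u=-(u\times H)\cdot\operatorname{curl}H$. The field is compact in $L^2_{t,x}$, as shown below. The Lorentz force then converges weakly in $L^1$, and it is paired only with bounded test fields, which converge uniformly in the effective-flux argument.

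Apply this result with

$$T=n,\qquad\delta=n^{-10},\qquad\rho_{0n}=\min(\rho_0,n),\qquad m_{0n}=m_0\rho_{0n}/\rho_0,\qquad H_{0n}=H_0,$$

where $m_{0n}=0$ on $\{\rho_0=0\}$. The initial energies are at most $E_0+|\Omega|/n$. Denote the solutions by $(\rho_n,u_n,H_n)$, and put $m_n=\rho_nu_n$ and $P_n=p(\rho_n)+n^{-10}\rho_n^9$.

Theorem 2 applies with

$$\mathbb S_n=\mu\nabla u_n+(\lambda+\mu)(\operatorname{div}u_n)I,\qquad F_n=\operatorname{curl}H_n\times H_n.$$

Indeed, the energy inequality bounds $F_n$ in $L^2_tL^1_x$. The resulting constants are uniform in $n$ and under forward translations in time.

The equations and the energy bounds give a diagonal subsequence such that, on every $(0,T)$,

$$\rho_n\to\rho\ \text{ in }C_wL^\gamma,\qquad m_n\to m\ \text{ in }C_wL^{2\gamma/(\gamma+1)},\qquad u_n\rightharpoonup u\ \text{ in }L^2H_0^1.$$

Since $u_n\times H_n$ is bounded in $L^{4/3}L^2$, the derivative $\partial_tH_n$ is bounded in $L^{4/3}V^*$. By Aubin–Lions and Arzelà–Ascoli, $H_n\to H$ strongly in $L^2_{t,x}$, weakly in $L^2V$, and in $C_wL^2$. Both magnetic nonlinearities therefore pass to the limit.

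Let $\mathcal Y_{t,x}$ be the Young measure of $(\rho_n)$. An overbar denotes a weak limit. By Theorem 2(a), $(P_n)$ is locally equi-integrable. Splitting at $\rho_n=\Lambda$ shows that $n^{-10}\rho_n^9\to0$ in $L^1_{\rm loc}$. Thus

$$P_n\rightharpoonup\overline p=\int p\,d\mathcal Y\quad\text{in }L^1_{\rm loc}.$$

### 5.2. The convective term

Let $r_j=2^{-j}$ for $j\ge1$, and define

$$\mathcal M_{n,j}(t,x)=\int_{|y|<r_j}\Big(\frac{|u_n(t,x)-u_n(t,x-y)|}{|y|^3}+\frac{|\nabla u_n(t,x-y)|}{|y|^2}\Big)dy.$$

**Lemma 5.1.** *Under (1.4), there are numbers $\varepsilon_j\to0$ such that, for every compact $K\subset(0,\infty)\times\Omega$ and all large $n$,*

$$\iint_K\rho_n(1+|u_n|)\,\mathcal M_{n,j}\le C_K\varepsilon_j\qquad(j\ge1).$$

**Proof.** We use the standard potential estimate and a kernel bound:

$$r^{-3}\int_{B_r}|u(x)-u(x-y)|\,dy\le C\int_{B_r}\frac{|\nabla u(x-y)|}{|y|^2}\,dy,\qquad\frac{\mathbf 1_{B_{r_l}}(y)}{|y|^2}\le C\sum_{i\ge l}r_i\eta_{r_i}(y).$$

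Summing over dyadic annuli gives

$$\mathcal M_{n,j}\le C\,\mathcal G_j*|\nabla u_n|,\qquad\mathcal G_j=\sum_{i\ge j}i\,r_i\,\eta_{r_i}.$$

It suffices to bound $\|\mathcal G_j*\vartheta\|_2$, where $\vartheta=\mathbf 1_K\rho_n(1+|u_n|)$.

The ratio $\eta_r(x-y)/\eta_r(x)$ lies between $e^{-|y|/r}$ and $e^{|y|/r}$. Hence, for $r'\le r/2$,

$$\eta_r*\eta_{r'}\le C\eta_r\le C\,\eta_r*\eta_r.$$

Since $\vartheta\ge0$, it follows that $\langle\eta_{r_i}*\vartheta,\eta_{r_l}*\vartheta\rangle\le C\|\eta_{r_i}*\vartheta\|_2^2$ for $l\ge i$. Expand the square, use $\sum_{l\ge i}lr_l\le Cir_i$, and apply Theorem 2(b):

$$\|\mathcal G_j*\vartheta\|_2^2\le C\sum_{i\ge j}i^2r_i^2\|\eta_{r_i}*\vartheta\|_2^2\le C_K\sum_{i\ge j}i^{\,2+\frac{3-4\kappa}{4\gamma+1}}\;2^{-i\frac{8\gamma-9}{4\gamma+1}}.$$

Let $\varepsilon_j^2$ be the last sum. The series converges for $\gamma>9/8$. For $\gamma=9/8$, it converges exactly when $(8\kappa-6)/11>3$, that is, when $\kappa>39/8$. ∎

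Let $\phi_j$ be a standard radial spatial mollifier supported in $B_{r_j}$. Then $|u_n-\phi_j*u_n|\le C\mathcal M_{n,j}$.

For a test function $\chi$ and fixed $j$, convergence in $C_w$ implies that $\phi_j*(\chi\rho_n)$ and $\phi_j*(\chi m_n)$ converge strongly in $L^2_{t,x}$. Therefore, in distributions,

$$\rho_n(\phi_j*u_n)\to\rho(\phi_j*u),\qquad m_n\otimes(\phi_j*u_n)\to m\otimes(\phi_j*u).$$

By Lemma 5.1, these limits differ from $m$ and from the measure $\overline{m\otimes u}$, respectively, by $O(\varepsilon_j)$ in local total variation. Since $\phi_j*u\to u$ a.e., we conclude that

$$m=\rho u,\qquad\rho_nu_n\otimes u_n\to\rho u\otimes u\ \text{ in }\mathcal D'.\tag{5.1}$$

### 5.3. The effective viscous flux

Let $T_1$ be smooth and concave, with $T_1(s)=s$ on $[0,1]$ and $T_1=2$ on $[3,\infty)$. Put $T_k(s)=kT_1(s/k)$. By (1.3), we may assume that $T_k(\rho_n)\to\overline{T_k}$ in $C_wL^2$ for every integer $k\ge1$.

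Let $\mathcal N=-1/(4\pi|x|)$ and $\mathcal N_j=\mathcal N-\phi_j*\mathcal N$. By the mean value property, $\mathcal N_j$ vanishes outside $B_{r_j}$. Uniformly in $j$,

$$|\nabla\mathcal N_j(x)|\le C|x|^{-2},\qquad|\nabla^2\mathcal N_j(x)|\le C|x|^{-3}\qquad(x\ne0).$$

Fix $k$, and put $b_n=T_k(\rho_n)$ and $\Phi=\nabla\mathcal N_j*b_n$. Then

$$|\Phi|\le C_kr_j,\qquad\operatorname{curl}\Phi=0,\qquad\operatorname{div}\Phi=b_n-\phi_j*b_n.$$

By (1.3), almost everywhere,

$$
\begin{aligned}
(\partial_t+u_n\cdot\nabla)\Phi(x)={}&\int\nabla^2\mathcal N_j(y)\big(u_n(x)-u_n(x-y)\big)\,b_n(x-y)\,dy\\
&+\nabla\mathcal N_j*\big((b_n-\rho_nT_k'(\rho_n))\operatorname{div}u_n\big)(x).
\end{aligned}
$$

The Dirac part of $\nabla^2\mathcal N_j$ cancels in the first term. Hence

$$|(\partial_t+u_n\cdot\nabla)\Phi|\le C_k\mathcal M_{n,j}.\tag{5.2}$$

Test the $n$-th momentum equation with $\chi\Phi$, where $\chi\in C_c^\infty((0,\infty)\times\Omega)$. Mollification justifies this test. Indeed, $\Phi$ and $\operatorname{div}\Phi$ are bounded, $\nabla\Phi\in L^\infty L^2$, and $\Phi_t\in L^2_{t,x}$. For fixed $n$, the bound $\rho_n\in L^\infty L^9$ gives $m_n\in L^2_{t,x}$ and $m_n\otimes u_n\in L^1L^2$.

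Write the viscous term as $(\lambda+2\mu)\nabla\operatorname{div}u_n-\mu\operatorname{curl}\operatorname{curl}u_n$. All terms in which $\Phi$ is not differentiated are $O(r_j)$, including the Lorentz term. The term $\iint\chi\,m_n\cdot(\partial_t+u_n\cdot\nabla)\Phi$ is $O(\varepsilon_j)$, by (5.2) and Lemma 5.1. What remains is

$$\Big|\iint\chi\,\big(P_n-(\lambda+2\mu)\operatorname{div}u_n\big)\big(T_k(\rho_n)-\phi_j*T_k(\rho_n)\big)\Big|\le C_{k,\chi}(\varepsilon_j+r_j).\tag{5.3}$$

For fixed $j$, the functions $\phi_j*T_k(\rho_n)$ converge boundedly and pointwise. They can therefore be paired with a weakly convergent sequence in $L^1$. Letting $n\to\infty$ and then $j\to\infty$, we obtain, almost everywhere,

$$(\lambda+2\mu)\big(\overline{T_k\operatorname{div}u}-\overline{T_k}\operatorname{div}u\big)=\overline{pT_k}-\overline p\,\overline{T_k}=:D_k.\tag{5.4}$$

### 5.4. Strong convergence of the density

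Let $Q_T=(0,T)\times\Omega$. Convexity gives $|p(s)-p(s')|\ge a|s-s'|^\gamma$. Therefore

$$D_k=\frac12\iint\big(p(s)-p(s')\big)\big(T_k(s)-T_k(s')\big)\,d\mathcal Y(s)\,d\mathcal Y(s')\ge\frac a2\int|T_k(s)-\overline{T_k}|^{\gamma+1}d\mathcal Y(s).\tag{5.5}$$

Let $O_k=\lim_n\|T_k(\rho_n)-\overline{T_k}\|_{L^{\gamma+1}(Q_T)}$. The left side of (5.4) is $\lambda+2\mu$ times the weak $L^2(Q_T)$ limit of $(T_k(\rho_n)-\overline{T_k})\operatorname{div}u_n$. Integrating (5.4) over $Q_T$ thus gives $O_k^{\gamma+1}\le CO_k$. Hence

$$\sup_kO_k<\infty.\tag{5.6}$$

This step needs no higher integrability of the pressure near $\partial\Omega$.

*Renormalization.* The functions $T_k(\rho_n)$ converge strongly in $L^2H^{-1}$. Passing to the limit in (1.3) gives, on $(0,T)\times\mathbb R^3$,

$$\partial_t\overline{T_k}+\operatorname{div}(\overline{T_k}u)=g_k:=\overline{(T_k-\rho T_k')\operatorname{div}u}.$$

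Since $\overline{T_k}$ is bounded, the DiPerna–Lions commutator lemma [DL] applies. For admissible $b$, the function $b(\overline{T_k})$ satisfies (1.3), with $\overline{T_k}$ in place of $\rho$ and with the additional source $b'(\overline{T_k})g_k$.

Suppose $b'=0$ on $[R,\infty)$, and take $k\ge2R$. On $\{\overline{T_k}\le R\}$,

$$0\le T_k(\rho_n)-\rho_nT_k'(\rho_n)\le T_k(\rho_n)\mathbf 1_{\{\rho_n\ge k\}}\le2|T_k(\rho_n)-\overline{T_k}|\,\mathbf 1_{\{|T_k(\rho_n)-\overline{T_k}|\ge k/2\}}.$$

By (5.6) and Cauchy–Schwarz, $\|b'(\overline{T_k})g_k\|_1\le Ck^{(1-\gamma)/2}$. Also $\overline{T_k}\uparrow\rho$. Letting $k\to\infty$ proves (1.3) for $(\rho,u)$.

The same commutator lemma gives $T_k(\rho)\in C([0,T];L^1)$. Since $T_k(\rho)\to\rho$ in $L^\infty L^1$, we have $\rho\in C([0,T];L^1)$, with $\rho(0)=\rho_0$.

*Entropy comparison.* Let $L_k(s)=s\int_1^sT_k(\sigma)\sigma^{-2}d\sigma$. This function is convex, satisfies $sL_k'-L_k=T_k$, and tends to $s\log s$ as $k\to\infty$.

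For $\epsilon>0$, the function $L_k(\cdot+\epsilon)$ is a linear function plus an admissible one. Use conservation of mass and (1.3), and let $\epsilon\to0$. This gives

$$\int_\Omega L_k(\rho(t))=\int_\Omega L_k(\rho_0)-\int_0^t\!\!\int_\Omega T_k(\rho)\operatorname{div}u,$$

and the same identity for each $n$. Subtract, integrate in $t$, and let $n\to\infty$. Using (5.4) and $D_k\ge0$,

$$0\le\iint_{Q_T}\big(\overline{L_k}-L_k(\rho)\big)\le T\,\|T_k(\rho)-\overline{T_k}\|_2\,\|\operatorname{div}u\|_2.\tag{5.7}$$

We have $|T_k(\rho)-\overline{T_k}|\le\int|s-\rho|\,d\mathcal Y(s)$. By (5.6) and Fatou's lemma, this majorant belongs to $L^{\gamma+1}(Q_T)\subset L^2(Q_T)$. The right side of (5.7) therefore tends to zero as $k\to\infty$.

Fatou's lemma now gives $\int s\log s\,d\mathcal Y=\rho\log\rho$ a.e. By strict convexity, $\mathcal Y=\delta_\rho$. Thus $\rho_n\to\rho$ in $L^1(Q_T)$, and $\overline p=p(\rho)$.

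Together with (5.1), this proves the momentum equation. The initial conditions follow from convergence in $C_w$. The energy is a convex lower semicontinuous functional of $(\rho,m,H)$, and the dissipation is weakly lower semicontinuous, so the energy inequality passes to the limit. Theorem 2(a) gives the stated integrability of $\rho$.

### 5.5. Large-time behavior

The assertion about $u$ and $\operatorname{curl}H$ follows from the energy inequality. Put $\rho_*=|\Omega|^{-1}\int_\Omega\rho_0$.

By Section 5.4, inequality (5.3) passes to the constructed solution. Its constant is unchanged when $\chi$ is translated forward in time.

Let $t_n\to\infty$, and consider the translates $(\rho,u,H)(t_n+\cdot)$ on $(0,1)\times\Omega$. They satisfy the hypotheses of Theorem 2 and inequality (5.3) uniformly. Along a subsequence, the derivations of (5.1), (5.4) and (5.5) therefore apply to them.

Their velocities tend to zero in $L^2H^1$, and their Lorentz forces tend to zero in $L^1$. Hence $D_k=0$ for all $k$. By (5.5), their densities converge strongly in $L^1$ to some $\rho_\infty$. The limiting equations are $\partial_t\rho_\infty=0$ and $\nabla p(\rho_\infty)=0$. Conservation of mass gives $\rho_\infty=\rho_*$.

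Choose an admissible $b\ge0$ that vanishes only at $\rho_*$. Then $\int_{t_n}^{t_n+1}\!\int_\Omega b(\rho)\to0$. By (1.3),

$$\Big|\frac d{dt}\int_\Omega b(\rho)\Big|\le C\|\nabla u\|_2,$$

so $\int_\Omega b(\rho(t_n))\to0$. Thus $\rho(t_n)\to\rho_*$ in measure. The uniform $L^\gamma$ bound gives convergence in $L^s$ for $s<\gamma$. Since the sequence $t_n$ was arbitrary, Theorem 1 is proved. ∎
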